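\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,fullpage}
\usepackage{hyperref}
\hypersetup{colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue}
\usepackage{enumitem}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newenvironment{enumalph}{\begin{enumerate}[label=\textup{(\alph*)}]}{\end{enumerate}}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\Jbar}{\bar J}
\newcommand{\kbar}{\bar k}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
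\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\newcommand{\defi}{\textsf}

\begin{document}

\title{Rational torsion on Jacobians of totally imaginary Picard curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Q[x]$ be a separable quartic with no real root, and let $J$ be the Jacobian of the genus three curve $y^3=f(x)$. When the discriminant of $f$ is a square, we prove that the order of $J(\Q)_{\mathrm{tors}}$ is bounded by an absolute constant and has no prime factor larger than $7$. This establishes the torsion conjecture for a two-dimensional family of abelian threefolds whose members can degenerate at any prescribed finite set of primes. With no hypothesis on the discriminant, we show that $J(\Q)$ has no point of prime order $\ell\equiv17\pmod{24}$.
\end{abstract}

\maketitle
\tableofcontents

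\section{Introduction}

\subsection{Motivation}

Let $A$ be an abelian variety of dimension $g$ over a number field $F$. The torsion conjecture predicts that $\#A(F)_{\mathrm{tors}}$ is bounded in terms of $g$ and $[F:\Q]$. For $g=1$ it was proved by Mazur \cite{Mazur} over $\Q$, where the torsion primes are $2,3,5,7$, and by Merel \cite{Merel} in general.

The conjecture is open for every $g\geq 2$, so one tries to prove it for particular families. If all members of a family have potentially good reduction at a fixed prime, a bound follows by reducing modulo that prime \cite{CX}. The difficulty lies in families that degenerate, because near a cusp there are $p$-adic torsion points of arbitrarily large order. A classical family of this kind is formed by the Jacobians of \defi{Picard curves}
\[
C_f\colon\ y^3=f(x),\qquad f \text{ a separable polynomial of degree } 4.
\]
These curves have genus three, and their moduli space is an open subset of a non-compact quotient of the complex $2$-ball.

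\subsection{Results}

Write $J_f$ for the Jacobian of $C_f$ and $\Delta(f)$ for the discriminant of $f$. We call a separable quartic $f\in\Q[x]$ \defi{totally imaginary} if it has no real root. We show that this archimedean condition restricts the rational torsion of $J_f$. Our first result is the torsion conjecture for such quartics with Galois group inside $A_4$.

\begin{thm}\label{thm:square}
Let $f\in\Q[x]$ be a totally imaginary quartic whose discriminant is a square. Then every prime dividing $\#J_f(\Q)_{\mathrm{tors}}$ is at most $7$, and $\#J_f(\Q)_{\mathrm{tors}}$ is bounded by an effectively computable absolute constant.
\end{thm}

The curves in Theorem \ref{thm:square} are Zariski dense in the moduli space of Picard curves. For every finite set of primes, some of their Jacobians fail to have potentially good reduction at each prime of the set (Remark \ref{rem:global}). The primes $2$ and $3$ do occur: for $f=x^4+64$ there is a rational point of order $12$ (Remark \ref{rem:twelve}).

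For a general discriminant, the bound depends only on the field $\Q(\sqrt{\Delta(f)})$.

\begin{thm}\label{thm:general}
Let $f\in\Q[x]$ be a totally imaginary quartic, and suppose that $J_f(\Q)$ has a point of prime order $\ell>7$. Then there is a prime $p\geq5$ such that $\ord_p\Delta(f)$ is odd, $f$ has no root in $\Q_p$, and $\ell\leq(p+1)^2$.
\end{thm}

Over a number field, the hypothesis at infinity becomes a parity condition. We say that a separable quartic $f\in F[x]$ is \defi{oddly imaginary} if the number of real places $v$ of $F$ for which $f$ has no root in $F_v$ is odd.

\begin{thm}\label{thm:fields}
For all positive integers $d$ and $p_0$ there is an effectively computable constant $c(d,p_0)$ with the following property. Let $F$ be a number field of degree $d$ and let $f\in F[x]$ be an oddly imaginary quartic. If $F(\sqrt{\Delta(f)})/F$ is unramified at all finite places of residue characteristic greater than $p_0$, then $\#J_f(F)_{\mathrm{tors}}\leq c(d,p_0)$.
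\end{thm}

Our last result makes no assumption on the discriminant, so it applies to all rational points of a nonempty open set of real quartics.

\begin{thm}\label{thm:seventeen}
Let $\ell\equiv17\pmod{24}$ be a prime.
\begin{enumalph}
\item If $f\in\Q[x]$ is a totally imaginary quartic, then $J_f(\Q)$ has no point of order $\ell$.
\item If $f$ is an oddly imaginary quartic over a number field $F$ of degree $d$, and $\ell>(1+3^{d/2})^6$, then $J_f(F)$ has no point of order $\ell$.
\end{enumalph}
\end{thm}

\subsection{Methods}

We reduce $J_f$ modulo a prime that depends on $f$ and is supplied by Hilbert reciprocity. The Galois action on the roots of $f$ has a second Stiefel--Whitney class in $\Br(\Q)[2]$, which is nonzero at infinity exactly when $f$ is totally imaginary. The class is then also nonzero at some prime $p$. At this prime $f$ is ramified and has no $p$-adic root. A study of the $\sqrt{-3}$-torsion shows that a toric part in the reduction would single out a root, so $J_f$ has potentially good reduction at $p$.

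We have no control on the size of $p$, so counting points modulo $p$ is not enough. Instead we use the action of $\Z[\omega]$ on $J_f$, where $\omega$ is a primitive cube root of unity. This action is not defined over $\Q$, so a rational point of prime order $\ell\geq5$ generates a plane in $J_f[\ell]$. The plane is isotropic for the Weil pairing, since $\Q(\omega)$ has only six roots of unity. If $\Delta(f)$ is a square and $p\geq5$, then inertia at $p$ acts on the roots by a double transposition, and its fixed part in the reduction has dimension at most one. An elliptic curve has no isotropic plane, and this gives Theorem \ref{thm:square}. Theorems \ref{thm:general} and \ref{thm:fields} are proved in the same way.

For Theorem \ref{thm:seventeen} we must also allow inertia to act by a transposition. The fixed part can then be an abelian surface, which does have isotropic planes. There are three possible shapes for the stable reduction of $C_f$. In each, a Frobenius-invariant isotropic point forces $3$ or $-6$ to be a square modulo $\ell$.

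\subsection{Previous work}

The closest earlier result is due to Laga and Shnidman \cite{LS}. They treat the one-dimensional family of bielliptic Picard curves $y^3=x^4+ax^2+b$ and show that the rational torsion of the Jacobian is killed by $12$. Laga, Schembri, Shnidman and Voight \cite{LSSV} bound the rational torsion of abelian surfaces with potential multiplication by a maximal quaternion order. In both settings the reduction is everywhere potentially good. Our Proposition \ref{prop:double} uses a technique of \cite[\S6]{LSSV}: one applies the geometric endomorphisms to a rational point and deduces that the field of definition of the endomorphisms contains roots of unity.

For a fixed prime $\ell$, Cadoret and Tamagawa \cite{CT} bound the $\ell$-primary torsion in any one-dimensional family. Dimitrov and Ramakrishnan \cite{DR15,DR25} use Albanese varieties of Picard modular surfaces to prove finiteness theorems for rational points, and to bound $\ell$-power isogenies in certain two-dimensional families of abelian threefolds, again for fixed $\ell$. Over function fields, uniform bounds have been obtained by Looper and Yap \cite{LY}.

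We rely on the local bounds of Clark and Xarles \cite{Clark,CX} and on the description of the stable reduction of superelliptic curves by Bouw and Wewers \cite{BW}. The reduction of Picard curves is analyzed in detail in \cite{BBW}. The Stiefel--Whitney class that we use is the one studied by Serre \cite{Serre}.

\subsection{Future directions}

We do not prove the torsion conjecture for all Picard curves over $\Q$. Our theorems say nothing about quartics with a real root, and for totally imaginary quartics the bound depends on $\Q(\sqrt{\Delta(f)})$. We also do not know whether the primes $5$ and $7$ occur in Theorem \ref{thm:square}. Deciding this would be the first step towards a list of the possible groups.

\subsection{Organization}

Sections \ref{sec:quartics}--\ref{sec:local} contain the preliminaries. Section \ref{sec:main} proves Theorems \ref{thm:square}--\ref{thm:fields}, and Section \ref{sec:transposition} proves Theorem \ref{thm:seventeen}. Explicit semistable models appear only in the last section.

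\subsection{Notation}

Throughout, $F$ is a field of characteristic zero and $f\in F[x]$ is a separable quartic. We write:
\begin{itemize}
\item $\Gal_F$ for the absolute Galois group of $F$, and $\mu(F)$ for its group of roots of unity;
\item $r_1,\dots,r_4\in\bar F$ for the roots of $f$, and $\infty$ for the unique point at infinity of $C_f$;
\item $J=J_f$, with Tate modules $T_\ell$ and $V_\ell=T_\ell\otimes\Q_\ell$;
\item $e_N$ for the Weil pairing on the $N$-torsion of a principally polarized abelian variety;
\item $\calO=\Z[\omega]\subset\bar F$ and $\theta=\omega-\bar\omega$, so that $\theta^2=-3$;
\item $\Nm(\alpha)=\alpha\bar\alpha$ for $\alpha$ in $\calO$ or in $\calO/\ell\calO$.
\end{itemize}

\section{Quartic polynomials and Hilbert reciprocity}\label{sec:quartics}

In this section $F$ is a number field. We find the place at which $J$ will be reduced.

\subsection{Critical places}

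\begin{definition}
A finite place $v$ of $F$ is \defi{critical} for $f$ if $f$ has no root in $F_v$ and the inertia group at $v$ acts nontrivially on the roots of $f$.
\end{definition}

\begin{prop}\label{prop:critical}
Every oddly imaginary quartic has a critical place.
\end{prop}

\begin{proof}
Let $w_2\in H^2(S_4,\Z/2\Z)$ be the second Stiefel--Whitney class of the permutation representation of $S_4$ on $\R^4$. Let $\epsilon$ generate $H^1(\Z/2\Z,\Z/2\Z)$. On the subgroup generated by a product of $j$ disjoint transpositions, where $j=1,2$, the total Stiefel--Whitney class is $(1+\epsilon)^j$. Hence $w_2$ restricts to zero for a transposition and to $\epsilon^2\neq0$ for a double transposition. Restriction to a Sylow $2$-subgroup is injective on cohomology with coefficients in $\Z/2\Z$, so $w_2$ also vanishes on the stabilizer $S_3$ of a letter.

Let $w\in H^2(\Gal_F,\Z/2\Z)=\Br(F)[2]$ be the pullback of $w_2$ under the action on the roots. By the previous paragraph, $w$ vanishes at each place $v$ such that $f$ has a root in $F_v$, and it is nonzero at each real place where $f$ has no root. It also vanishes at each finite place where the action is unramified, because $H^2(\hat\Z,\Z/2\Z)=0$. Thus $w$ is nonzero at an odd number of infinite places. The local invariants of $w$ sum to zero, so $w$ is nonzero at some finite place, and this place is critical.
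\end{proof}

\subsection{Inertia at a critical place}

\begin{lemma}\label{lem:cycletype}
Let $v\nmid6$ be a critical place. The image of inertia in $S_4$ is generated by a transposition, a double transposition or a $4$-cycle. It is generated by a double transposition if and only if $F(\sqrt{\Delta(f)})/F$ is unramified at $v$.
\end{lemma}

\begin{proof}
The ramification is tame, so the image of inertia is a nontrivial cyclic group. If it were generated by a $3$-cycle, it would fix exactly one root. That root would be fixed by the decomposition group, which normalizes inertia, and so would lie in $F_v$. The second assertion holds because $\Gal_F$ acts on $\sqrt{\Delta(f)}$ through the sign character.
\end{proof}

\section{Endomorphisms, pairings and the Galois action}\label{sec:endo}

\subsection{The module generated by a rational point}

The automorphism $(x,y)\mapsto(x,\omega y)$ of $C_f$ has quotient $\mathbb P^1$, so it induces an embedding $\calO\hookrightarrow\End(J_{\bar F})$. The module $T_\ell$ is free of rank $3$ over $\calO\otimes\Z_\ell$. For $\alpha\in\calO$, $g\in\Gal_F$ and $P,Q\in J[N]$ we have
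\begin{equation}\label{eq:compat}
g(\alpha P)=g(\alpha)\,g(P),\qquad e_N(\alpha P,Q)=e_N(P,\bar\alpha Q).
\end{equation}

\begin{lemma}\label{lem:plane}
Suppose that $\omega\notin F$, and let $P\in J(F)$ have order $N$. If $a,b\in\Z$ satisfy $aP+b\theta P=0$, then $N\mid 2a$ and $N\mid 6b$. In particular, if $N=\ell\geq5$ is prime, then $\calO P\simeq(\Z/\ell\Z)^2$.
\end{lemma}

\begin{proof}
Applying an element of $\Gal_F$ that sends $\theta$ to $-\theta$ gives $aP-b\theta P=0$. Hence $2aP=0$ and $2b\theta P=0$. Multiplying the last equation by $\theta$ gives $6bP=0$.
\end{proof}

\subsection{The \texorpdfstring{$\sqrt{-3}$}{sqrt(-3)}-torsion}

Let $D_i\in J(\bar F)$ be the class of $(r_i,0)-\infty$. The following description is standard; see \cite{Schaefer}.

\begin{lemma}\label{lem:theta}
The points $D_1,\dots,D_4$ induce an isomorphism of $\Gal_F$-modules
\[
\F_3^4/\langle(1,1,1,1)\rangle\xrightarrow{\ \sim\ }J[\theta],
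\]
where $\Gal_F$ permutes the coordinates as it permutes the roots.
\end{lemma}

\begin{proof}
Each $D_i$ is fixed by $\omega$, hence killed by $\theta$, and the divisor of $y$ shows that $\sum D_i=0$. If $\sum a_iD_i=0$, then $\prod(x-r_i)^{a_i}$ is a cube in $\bar F(C_f)$. By Kummer theory it is a power of $f$ times a cube in $\bar F(x)$, so the $a_i$ are all congruent modulo $3$. The map is therefore injective, and both sides have order $27$.
\end{proof}

Multiplication by $\theta$ maps $J[3]$ onto $J[\theta]$. By \eqref{eq:compat}, the formula
\[
\langle\theta P,\theta Q\rangle=e_3(P,\theta Q)\qquad(P,Q\in J[3])
\]
gives a well-defined, symmetric and nondegenerate pairing on $J[\theta]$.

\begin{lemma}\label{lem:isotropic}
The isotropic lines in $J[\theta]$ are the four distinct lines $\F_3D_i$.
\end{lemma}

\begin{proof}
The statement is geometric, so we may assume $F=\C$. Over the space of separable complex quartics the groups $J[\theta]$ form a local system. Its monodromy preserves the pairing and induces every permutation of the $D_i$. The set of isotropic lines is therefore a union of $S_4$-orbits. By Lemma \ref{lem:theta}, the thirteen lines of $J[\theta]$ form three orbits, represented by $D_1$, $D_1+D_2$ and $D_1-D_2$, of sizes $4$, $3$ and $6$. A smooth conic over $\F_3$ has four points, so the isotropic lines form the first orbit.
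\end{proof}

\section{Picard Jacobians over local fields}\label{sec:local}

In this section $F$ is a number field and $v$ is a finite place of $F$. We write $k$ for its residue field, $q=\#k$, $p$ for the characteristic of $k$, $e_v$ for the ramification index of $F_v/\Q_p$, and $I\subset\Gal_{F_v}$ for the inertia group.

\subsection{Potentially good reduction}

\begin{prop}\label{prop:potgood}
If $f$ has no root in $F_v$, then $J$ has potentially good reduction at $v$.
\end{prop}

\begin{proof}
Suppose that the reduction is not potentially good. Over a finite extension of $F_v$, the variety $J$ has semistable reduction with positive toric rank. Let $T^{\mathrm t}\subset T_3$ be the toric part, that is, the Tate module of the torus in the Raynaud uniformization. It is a nonzero $\Z_3$-direct summand of $T_3$, and it is totally isotropic for the Weil pairing by Grothendieck's orthogonality theorem. This holds for $p=3$ as well as for $p\neq3$ \cite[Expos\'e IX, 2.4 and 5.2]{SGA7}. By functoriality, $T^{\mathrm t}$ is stable under $\calO$ and under $\Gal_{F_v}$.

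Thus $W=T^{\mathrm t}/3T^{\mathrm t}$ is a nonzero free $\calO/3\calO$-submodule of $J[3]$ which is Galois-stable and totally isotropic for $e_3$. It follows that $\theta W$ is a nonzero Galois-stable subspace of $J[\theta]$, totally isotropic for $\langle\ ,\,\rangle$. Since $J[\theta]$ is nondegenerate of dimension $3$, this subspace is a line. By Lemma \ref{lem:isotropic} it equals $\F_3D_i$ for a unique $i$, and then $r_i\in F_v$.
\end{proof}

We will use the following local bounds; see \cite[Main Theorem]{Clark} and \cite{CX}.

\begin{theorem}[Clark, Xarles]\label{thm:CX}
Let $A/F_v$ be an abelian variety of dimension $g$ with potentially good reduction.
\begin{enumalph}
\item The prime-to-$p$ part of $\#A(F_v)_{\mathrm{tors}}$ is at most $(1+\sqrt q)^{2g}$.
\item $\#A(F_v)_{\mathrm{tors}}$ is bounded by an explicit function of $g$, $p$ and $[F_v:\Q_p]$.
\end{enumalph}
\end{theorem}

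\subsection{The action of inertia}\label{subsec:inertia}

For the rest of this section, $v$ is critical for $f$. By Proposition \ref{prop:potgood}, $J$ acquires good reduction over a finite extension of $F_v$. Let $\Jbar$ be the reduction, a principally polarized abelian threefold over $\kbar$ with an action of $\calO$, and let $P\mapsto\bar P$ be the reduction map.

We recall some facts from \cite[\S2]{ST}. The group $I$ acts on the polarized variety $\Jbar$ through a finite group $\Phi$ of automorphisms, and the reduction map is equivariant. The group $\Phi$ acts faithfully on $T_\ell=T_\ell\Jbar$ for every $\ell\neq p$. Moreover, $J$ has good reduction over an extension of degree $\#\Phi$ of the maximal unramified extension $F_v^{\mathrm{nr}}$. The kernel of reduction is the group of points of a formal group. It has no prime-to-$p$ torsion, and it has no torsion at all when the absolute ramification index is less than $p-1$. Hence
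\begin{equation}\label{eq:injective}
J(F_v^{\mathrm{nr}})[N]\to\Jbar(\kbar)\ \text{ is injective if }\ p\nmid N\ \text{ or }\ e_v\cdot\#\Phi<p-1.
\end{equation}

\begin{lemma}\label{lem:Phi}
\hfill
\begin{enumalph}
\item No prime $\ell\geq5$ divides $\#\Phi$.
\item Suppose that $p\geq5$. Then $\Phi$ is cyclic and commutes with $\calO$. If a generator $\sigma$ acts on the roots of $f$ with order $m$, then $\#\Phi$ is $m$ or $3m$. In particular $\#\Phi\mid12$.
\end{enumalph}
\end{lemma}

\begin{proof}
(a) A subgroup of $\Phi$ of index at most $2$ commutes with $\calO$, so an element $\gamma$ of order $\ell$ would commute with $\calO$. The field $\Q(\omega,\zeta_\ell)$, of degree $2(\ell-1)\geq8$, would then act up to isogeny on the nonzero abelian variety $(\gamma-1)\Jbar$. This is impossible in dimension at most $3$.

(b) By (a) the action of $I$ is tame, so $\Phi$ is cyclic. It commutes with $\calO$ because $\omega\in F_v^{\mathrm{nr}}$. By Lemma \ref{lem:theta}, $\sigma$ has order $m$ on $J[\theta]\simeq T_3/\theta T_3$. The eigenvalues of $\sigma^m$ on $T_3$ are therefore roots of unity congruent to $1$ modulo $\sqrt{-3}$ in $\bar\Z_3$. Such a root of unity is a cube root of unity, so $\sigma^{3m}=1$. Finally $m\in\{2,4\}$ by Lemma \ref{lem:cycletype}.
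\end{proof}

\subsection{Counting points}

Over $\Q$, the action of $\calO$ improves the bound of Theorem \ref{thm:CX}(a).

\begin{lemma}\label{lem:count}
Let $F=\Q$ and let $p$ be a critical prime. Suppose that $J(\Q)$ has a point $P$ of prime order $\ell\geq5$, with $\ell\neq p$. Then $\ell\leq(p+1)^2$. If $p\in\{2,3\}$, then $\ell\leq7$.
\end{lemma}

\begin{proof}
Let $B/\F_p$ be the abelian part of the special fiber of the N\'eron model of $J$. The toric part is trivial, so $V_\ell^I\simeq V_\ell B$, and a Frobenius element $\varphi$ satisfies $\det(1-\varphi\mid T_\ell^I)=\#B(\F_p)$. By Lemma \ref{lem:Phi}(a) we have $J[\ell]^I=T_\ell^I/\ell T_\ell^I$. Consequently $\#J(\Q_p)[\ell]$ divides $\#B(\F_p)$.

Suppose first that $p\neq3$. The module $J[\theta]$ is ramified, so $J$ has bad reduction and $\dim B\leq2$. If $p\equiv1\pmod3$, then $\calO P\subset J(\Q_p)$. Lemma \ref{lem:plane} gives $\ell^2\leq(1+\sqrt p)^4$, which suffices. If $p\equiv2\pmod3$, then $\theta$ acts invertibly on $V_\ell^I$ and anticommutes with $\varphi$. The eigenvalues of $\varphi$ thus come in pairs $\pm\lambda$ with $|\lambda|^2=p$, and there are at most two pairs. Hence $\ell\leq\prod|1-\lambda^2|\leq(p+1)^2$. For $p=2$ this gives $\ell\leq7$.

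Now let $p=3$, and let $I'\subset I$ be the inertia group of $\Q_3(\omega)$. The group $I/I'$ acts on $V_\ell^{I'}$ by an involution that anticommutes with $\theta$. Its two eigenspaces have equal dimension, so $\dim V_\ell^I\leq3$ and $\dim B\leq1$. (This also follows from \cite[\S3]{BBW}.) Therefore $\ell\leq\#B(\F_3)\leq7$.
\end{proof}

\subsection{Double transpositions}

The next bound is independent of the size of the residue field.

\begin{prop}\label{prop:double}
Suppose that $\omega\notin F$, that $v\nmid6$ is critical, and that some element of $I$ acts on the roots as a double transposition. Let $P\in J(F)$ have order $N$, and assume that $p\nmid N$ or $e_v\cdot\#\Phi<p-1$. Then $N$ divides $24\cdot\#\mu(F(\omega))$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Phi}(b), the element $\tau\in\Phi$ of order $2$ acts on the roots as a double transposition. Let $E=(1+\tau)\Jbar$. Its dimension is the rank of $T_3^\tau$ over $\calO\otimes\Z_3$, which equals $\dim_{\F_3}J[\theta]^\tau$. By Lemma \ref{lem:theta} this is $1$, so $E$ is an elliptic curve.

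Let $M\subset J(F(\omega))$ be the group generated by $2P$ and $2\theta P$, and put $n=N/\gcd(N,12)$. By Lemma \ref{lem:plane}, every relation $2aP+2b\theta P=0$ has $n\mid a$ and $n\mid b$. So $M$ has a quotient isomorphic to $(\Z/n\Z)^2$, and hence also a subgroup $M'$ isomorphic to $(\Z/n\Z)^2$.

The points $P$ and $\theta P$ are fixed by $I$. Thus $2\bar P=(1+\tau)\bar P$ and $2\theta\bar P=(1+\tau)\theta\bar P$ lie on $E$. By \eqref{eq:injective}, reduction embeds $M'$ in $E(\kbar)$. It follows that $p\nmid n$ and that $M'$ maps onto $E[n]$.

Choose $Q\in E[n]$ of order $n$, and $R\in\Jbar[n]$ such that $e_n(Q,R)$ has order $n$. Then $R+\tau R\in E[n]$, and
\[
e_n(Q,R+\tau R)=e_n(Q,R)\,e_n(\tau Q,R)=e_n(Q,R)^2.
\]
The Weil pairing commutes with reduction, so on $M'$ it takes a value of order $n/\gcd(n,2)$. All points of $M'$ are defined over $F(\omega)$, so this value lies in $\mu(F(\omega))$. Since $N\mid12n$, the result follows.
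\end{proof}

\section{Proof of Theorems \ref{thm:square}--\ref{thm:fields}: reduction at a critical place}\label{sec:main}

If $f$ is oddly imaginary, then $F$ has a real place and so $\omega\notin F$. Over $\Q$, a quartic is oddly imaginary if and only if it is totally imaginary.

\subsection{Torsion primes}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We have $\ell\geq11$. By Proposition \ref{prop:critical} there is a critical prime $p$, and $p\geq5$ by Lemma \ref{lem:count}.

Suppose that $\ord_p\Delta(f)$ is even. By Lemma \ref{lem:cycletype} the image of inertia in $S_4$ is generated by a double transposition, so $\#\Phi\leq6$ by Lemma \ref{lem:Phi}. Either $p\neq\ell$, or $p=\ell\geq11$ and $\#\Phi<p-1$. In both cases Proposition \ref{prop:double} gives $\ell\mid144$, a contradiction.

Hence $\ord_p\Delta(f)$ is odd. The inequality $\ell\leq(p+1)^2$ is trivial if $p=\ell$, and otherwise it follows from Lemma \ref{lem:count}.
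\end{proof}

\subsection{The order of the torsion subgroup}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Let $v$ be a critical place, of residue characteristic $p$. By Proposition \ref{prop:potgood}, $J$ has potentially good reduction at $v$. If $p\leq\max(p_0,6d+1)$, then Theorem \ref{thm:CX}(b) bounds $\#J(F)_{\mathrm{tors}}$ in terms of $d$ and $p_0$.

Otherwise $v\nmid6$ and $v$ is unramified in $F(\sqrt{\Delta(f)})$. By Lemmas \ref{lem:cycletype} and \ref{lem:Phi}, inertia acts on the roots through a double transposition and $e_v\cdot\#\Phi\leq6d<p-1$. Proposition \ref{prop:double} then applies to every torsion point of $J(F)$. Since $J(F)_{\mathrm{tors}}$ is generated by six elements, its order is at most $(24\cdot\#\mu(F(\omega)))^6$. This is bounded effectively in terms of $d$, because $F(\omega)$ has degree $2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
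The first assertion follows from Theorem \ref{thm:general}. The second is the case $d=p_0=1$ of Theorem \ref{thm:fields}.
\end{proof}

\begin{remark}
In the setting of Theorem \ref{thm:square}, the proof shows that $J(\Q)_{\mathrm{tors}}$ is killed by $144$ whenever there is a critical prime $p\geq11$. By Propositions \ref{prop:critical} and \ref{prop:potgood}, such a prime exists if $J$ has potentially good reduction at none of $2,3,5,7$.
\end{remark}

\subsection{Examples}

\begin{remark}\label{rem:global}
Let $S$ be a finite set of primes, and let $L$ be an imaginary quadratic field in which they all split. For $\alpha,\beta\in L$, the quartic
\[
f=(x-\alpha)(x-\bar\alpha)(x-\beta)(x-\bar\beta)
\]
satisfies the hypotheses of Theorem \ref{thm:square} whenever it is separable. These quartics are Zariski dense among monic quartics. By weak approximation in $L$, their roots can be made to approximate any four elements of $\Q_p$, simultaneously for all $p\in S$.

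The Jacobian of $y^3=x(x-t)(x+t)(x-1)$ has positive potential toric rank at $t=0$. So as $t\to0$ in $\Q_p$, its moduli point tends to the boundary of the minimal compactification of $\mathcal A_3$ over $\Z$ \cite[Chapter V]{FC}. For small $t$ it therefore does not have potentially good reduction, and the same is true for all nearby quartics. Hence we can choose $\alpha$ and $\beta$ so that $J_f$ has potentially good reduction at no prime of $S$.
\end{remark}

\begin{remark}\label{rem:twelve}
The quartic $f=x^4+64=(x^2+4x+8)(x^2-4x+8)$ is totally imaginary, with discriminant $2^{26}$. If $r_1,r_2$ are the roots of the first factor, then $D_1+D_2$ is a rational point of order $3$. The function $y-4$ has divisor $4(0,4)-4\infty$, and $C_f$ is not hyperelliptic, so the class of $(0,4)-\infty$ has order $4$.
\end{remark}

\section{Proof of Theorem \ref{thm:seventeen}: inertia acting by a transposition}\label{sec:transposition}

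We keep the notation of Section \ref{sec:local}. Proposition \ref{prop:double} covers double transpositions and $4$-cycles, and we now treat the remaining case of Lemma \ref{lem:cycletype}. In \S\S\ref{subsec:stable}--\ref{subsec:frobenius}, $v\nmid6$ is a critical place at which the image of inertia in $S_4$ is generated by a transposition.

\subsection{The stable reduction}\label{subsec:stable}

The decomposition group preserves the pair of roots exchanged by inertia, as well as the complementary pair. Since $f$ has no root in $F_v$, it is a product of two irreducible quadratics, one ramified and one unramified. After an affine change of $x$ over $F_v$, we have
\begin{equation}\label{eq:normalform}
f=c\,\bigl((x-b)^2-t\bigr)(x^2-u),
\end{equation}
where $b,c,t,u\in F_v$, the valuation of $t$ is odd, and $u$ is a nonsquare unit.

Fix a Frobenius element $\varphi\in\Gal_{F_v}$, so that $\varphi(\sqrt u)=-\sqrt u$. Choose $\sigma\in I$ with $\sigma(\sqrt t)=-\sqrt t$, and put $\tau=\sigma^3$.

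We recall the description of a semistable model of $C_f$ from \cite[\S\S3--4]{BW}, which is valid because $p\neq3$. Over a sufficiently large finite Galois extension of $F_v$, take the stable model of $\mathbb P^1$ marked by $\infty$ and the roots of $f$. Its normalization in the function field of $C_f$ is semistable, and the Galois action extends to it. The components of the marked line correspond to the \defi{clusters}, meaning the sets of at least two roots cut out by a disc. Suppose that the smallest disc containing a cluster is $|x-x_0|\leq|\varrho|$. Put $x=x_0+\varrho X$ and $y=\eta Y$, with $\eta$ chosen so that $\eta^{-3}f(x_0+\varrho X)$ is a primitive polynomial. The part of the special fiber above the corresponding component is then birational to the reduction of $Y^3=\eta^{-3}f(x_0+\varrho X)$.

In our situation we can always take $x_0\in F_v$ and $\eta^3\in F_v$. An element $g\in\Gal_{F_v}$ then acts on the $\kbar$-points of this reduction by
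\begin{equation}\label{eq:action}
(X,Y)\longmapsto\Bigl(\frac{g(\varrho)}{\varrho}\,g(X),\ \zeta\,g(Y)\Bigr)\qquad\text{for some }\zeta\in\mu_3.
\end{equation}

The four roots always form a cluster; call its component $Y_0$. The pair $\mathfrak t=\{b\pm\sqrt t\}$ and the pair $\mathfrak u=\{\pm\sqrt u\}$ may or may not be clusters. Since $|\sqrt t|\notin|F_v^\times|$, exactly one of the following cases holds. In the equation in the first row, $b$ and $u$ denote their residue classes, and $b^2-u\neq0$ in $k$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
 & \text{condition} & \text{other clusters} & (x_0,\varrho)\text{ for }Y_0 & \text{equation of }Y_0\\ \hline
\mathrm{I} & |b|\leq1,\ |t|<1 & \mathfrak t & (b,1) & Y^3=X^2\bigl((X+b)^2-u\bigr)\\
\mathrm{II} & |\sqrt t|>\max(1,|b|) & \mathfrak u & (0,\sqrt t) & Y^3=X^2(X^2-1)\\
\mathrm{III} & |b|>\max(1,|\sqrt t|) & \mathfrak t,\ \mathfrak u & (0,b) & Y^3=X^2(X-1)^2
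\end{array}
\]
The curve $Y_0$ has genus $2$ in cases I and II, and genus $1$ in case III.

For $\mathfrak t$ we take $(x_0,\varrho)=(b,\sqrt t)$, and for $\mathfrak u$ we take $(x_0,\varrho)=(0,\sqrt u)$. The resulting components $Y_{\mathfrak t}$ and $Y_{\mathfrak u}$ are both identified with the elliptic curve
\[
E\colon\ Y^3=X^2-1
\]
over $k$, with origin at infinity. On $E$, the element $\omega$ acts by $Y\mapsto\omega Y$ and $-1$ acts by $X\mapsto-X$. Let $\pi$ be the $q$-power Frobenius of $E$. By \eqref{eq:action},
\begin{equation}\label{eq:tails}
\tau\text{ acts on }Y_{\mathfrak t}\text{ as }-1,\qquad\varphi\text{ acts on }Y_{\mathfrak u}(\kbar)\text{ as an element of }-\mu_3\,\pi.
\end{equation}

No cluster has three elements, so the cover is totally ramified above each node and the dual graph of the special fiber is a tree. Therefore $\Jbar$ is the product of the Jacobians of the components. This decomposition respects the principal polarizations and the actions of $\calO$ and $\Gal_{F_v}$.

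\subsection{Isotropic points fixed by Frobenius}\label{subsec:frobenius}

Let $\ell\geq5$ be a prime with $\ell\equiv2\pmod3$. Then $\calO/\ell\calO$ is a field, on which $\varphi$ acts either trivially or by conjugation.

\begin{lemma}\label{lem:norm}
If $\alpha\in(\calO/\ell\calO)^\times$ satisfies $\varphi(\alpha)\in-\mu_3\,\alpha$, then $3\Nm(\alpha)$ is a square in $\F_\ell$.
\end{lemma}

\begin{proof}
We have $\varphi(\alpha^3)=-\alpha^3$. Hence $\varphi$ acts by conjugation and $\alpha^3=s\theta$ for some $s\in\F_\ell^\times$. Taking norms gives $\Nm(\alpha)^3=3s^2$.
\end{proof}

\begin{prop}\label{prop:transposition}
Let $P\in J(F_v)$ have order $\ell$ and satisfy $e_\ell(P,\theta P)=1$. Assume that $p\neq\ell$ or $12e_v<\ell-1$. Then $3$ or $-6$ is a square modulo $\ell$.
\end{prop}

\begin{proof}
By \eqref{eq:injective} and Lemma \ref{lem:Phi}, the reduction $\bar P$ is nonzero. Its components are fixed by $\tau$ and $\varphi$. If $\mathfrak t$ is a cluster, then the component of $\bar P$ on $Y_{\mathfrak t}$ vanishes by \eqref{eq:tails}.

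\underline{Case I.} Here $\bar P\in\Jac(Y_0)[\ell]$. We first construct an involution of $Y_0$. Put $z=Y/X$ and $w=X-(b^2-u)/X$. Then $z^3=X+2b+(b^2-u)/X$, so $z$ and $w$ generate the function field of $Y_0$, and
\[
w^2=z^6-4bz^3+4u.
\]
In these coordinates $\omega$ acts by $(z,w)\mapsto(\omega z,w)$, and $\varphi$ acts by $(z,w)\mapsto(\zeta z^q,w^q)$ for some $\zeta\in\mu_3$. Choose $s,\gamma\in\kbar$ with $s^2=\gamma^3=4u$, and define
\[
\iota(z,w)=(\gamma/z,\ sw/z^3).
\]
This is an involution of $Y_0$, and $\iota\omega=\bar\omega\iota$. We have $\gamma^q\in\mu_3\gamma$, and $s^q=-s$ because $u$ is not a square in $k$. The hyperelliptic involution acts as $-1$ on the Jacobian, so
\begin{equation}\label{eq:iota}
\varphi\iota\varphi^{-1}\in-\mu_3\,\iota\qquad\text{on }\Jac(Y_0)(\kbar).
\end{equation}

We claim that $\iota\bar P\in\calO\bar P$. The group $\calO\bar P$ has order $\ell^2$. If $p=\ell$, it is all of $\Jac(Y_0)(\kbar)[\ell]$, and the claim is clear. If $p\neq\ell$, it is an isotropic plane in the four-dimensional symplectic space $\Jac(Y_0)[\ell]$, so it is its own orthogonal complement. For each $\beta\in\calO$, the endomorphism $\beta\iota$ has adjoint $\iota\bar\beta=\beta\iota$. Since $e_\ell$ is alternating and $\ell$ is odd, this gives $e_\ell(\bar\beta\bar P,\iota\bar P)=e_\ell(\bar P,\beta\iota\bar P)=1$. Thus $\iota\bar P$ is orthogonal to $\calO\bar P$, which proves the claim.

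Write $\iota\bar P=\alpha\bar P$ with $\alpha\in\calO/\ell\calO$. Applying $\iota$ gives $\Nm(\alpha)=1$. Applying $\varphi$ and using \eqref{eq:iota} gives $\varphi(\alpha)\in-\mu_3\,\alpha$. By Lemma \ref{lem:norm}, $3$ is a square modulo $\ell$.

\underline{Cases II and III.} Choose a cube root of $4$ in $\kbar$, and define $\rho\colon Y_0\to E$ by
\[
\rho(X,Y)=
\begin{cases}
\bigl(2X^2-1,\ 4^{1/3}\,Y\bigr)&\text{in case II},\\
\bigl(2X-1,\ 4^{1/3}\,X(X-1)/Y\bigr)&\text{in case III}.
\end{cases}
\]
In case II, $\tau$ acts on $Y_0$ by $(X,Y)\mapsto(-X,Y)$. The map $\rho$ is the quotient by this involution, and it commutes with $\omega$. In case III, $\rho$ is an isomorphism and $\rho\omega=\bar\omega\rho$. In both cases $\rho^*$ is injective on $E(\kbar)[\ell]$, and its image contains every $\tau$-invariant point of $\Jac(Y_0)(\kbar)[\ell]$. By \eqref{eq:action}, the action of $\varphi$ on $Y_0(\kbar)$ descends through $\rho$ to an element of $\mu_3\,\pi$.

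Write the components of $\bar P$ on $Y_0$ and $Y_{\mathfrak u}$ as $\rho^*P_1$ and $P_2$, where $P_1,P_2\in E(\kbar)[\ell]$ are not both zero. The curve $E$ is supersingular in characteristic $\ell$, because $\ell\equiv2\pmod 3$, so we must have $p\neq\ell$. Invariance under $\varphi$ and \eqref{eq:tails} give
\begin{equation}\label{eq:signs}
\pi P_1\in\mu_3\,P_1,\qquad\pi P_2\in-\mu_3\,P_2.
\end{equation}
Pullback by $\rho$ raises the Weil pairing to the power $\deg\rho$. It commutes with $\theta$ in case II and anticommutes with $\theta$ in case III. The hypothesis $e_\ell(P,\theta P)=1$ therefore becomes
\begin{equation}\label{eq:isotropy}
e_\ell(P_1,\theta P_1)^m\,e_\ell(P_2,\theta P_2)=1,
\end{equation}
where $m=2$ in case II and $m=-1$ in case III.

Now $E[\ell]$ is a line over $\calO/\ell\calO$. For nonzero $R\in E[\ell]$, the points $R,\theta R$ form an $\F_\ell$-basis, so $e_\ell(R,\theta R)\neq1$. Hence \eqref{eq:isotropy} forces both $P_1$ and $P_2$ to be nonzero, and $P_2=\alpha P_1$ for some $\alpha\in(\calO/\ell\calO)^\times$. Since $e_\ell(P_2,\theta P_2)=e_\ell(P_1,\theta P_1)^{\Nm(\alpha)}$, we get $\Nm(\alpha)=-m$. Since $\pi\alpha=\varphi(\alpha)\pi$, the relations \eqref{eq:signs} give $\varphi(\alpha)\in-\mu_3\,\alpha$. By Lemma \ref{lem:norm}, $-3m$ is a square modulo $\ell$. This number is $-6$ in case II and $3$ in case III.
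\end{proof}

\subsection{Primes congruent to \texorpdfstring{$17$}{17} modulo \texorpdfstring{$24$}{24}}

\begin{proof}[Proof of Theorem \ref{thm:seventeen}]
We prove both parts together, taking $F=\Q$ and $d=1$ in (a). In either part we have $12d<\ell-1$. In particular $\ell-1>[F(\omega):\Q]$, so $\ell\nmid24\cdot\#\mu(F(\omega))$.

Suppose that $P\in J(F)$ has order $\ell$, and let $v$ be a critical place (Proposition \ref{prop:critical}). Then $v\nmid6$. In (a) this follows from Lemma \ref{lem:count}, and in (b) it follows from Proposition \ref{prop:potgood} and Theorem \ref{thm:CX}(a).

By Lemma \ref{lem:Phi} we have $e_v\cdot\#\Phi\leq12d<\ell-1$. So Proposition \ref{prop:double} shows that no element of inertia acts as a double transposition, whether or not $v$ divides $\ell$. The square of a $4$-cycle is a double transposition. By Lemma \ref{lem:cycletype}, the image of inertia is therefore generated by a transposition.

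Finally, $e_\ell(P,\theta P)$ is an $\ell$-th root of unity in $F(\omega)$, so it equals $1$. By Proposition \ref{prop:transposition}, $3$ or $-6$ is a square modulo $\ell$. But for $\ell\equiv17\pmod{24}$, the number $-2$ is a square modulo $\ell$ and $3$ is not. This is a contradiction.
\end{proof}

\end{document}
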